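# On the non-concentration of the chromatic number of random graphs.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every large $n$ the chromatic number of $G(n,1/2)$ is spread over at least $n^{\lambda(n)-o(1)}$ values, where $\lambda(n)\ge 1/4$ is the exponent of the Zigzag Conjecture. This proves the lower-bound half of that conjecture. Earlier lower bounds held only along an unspecified subsequence of values of $n$.

## 1 Introduction

How much the chromatic number $\chi$ of $G(n,1/2)$ varies is a long-standing question. Its typical value is $(1+o(1))n/(2\log_2 n)$ [4]. Shamir and Spencer [16] showed that its fluctuations are at most of order $\sqrt n$, and Alon lowered this to $\sqrt n/\log n$ (see [15]). Erdős, in his appendix to the first edition of [3], and Bollobás [5] asked for a bound in the other direction, even one that merely tends to infinity.

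The expected answer depends on $n$. Let $\mu_u=\binom nu2^{-\binom u2}$ be the expected number of independent $u$-sets, and put
$$a=\lfloor 2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1\rfloor,\qquad \mu_a=n^{\theta},\qquad \lambda(n)=\max\Big(\frac\theta2,\frac{1-\theta}2\Big).$$
Then $-o(1)\le\theta\le1+o(1)$. The Zigzag Conjecture of Bollobás, Heckel, Morris, Panagiotou, Riordan and Smith (see [11]) has two halves. The first says that some interval of length $n^{\lambda(n)+o(1)}$ contains $\chi$ with high probability (whp). The second says that every interval of length $n^{\lambda(n)-\varepsilon}$ has probability $o(1)$.

The first lower bound is due to Heckel [9], who showed that intervals of length $n^{1/4-\varepsilon}$ cannot contain $\chi$ whp. Heckel and Riordan [11] raised the exponent to $1/2-\varepsilon$. With an estimate of Heckel and Panagiotou [10], they reached order $\sqrt n\log\log n/\log^3n$. These proofs compare a long chain of values of $n$ and find large fluctuations somewhere along it. They give no information about a prescribed $n$, and they allow $\chi$ to be concentrated on one value for most $n$. To our knowledge, no lower bound tending to infinity along all $n$ was known.

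This paper proves the second half of the conjecture.

**Theorem 1.1.** *For every $\varepsilon>0$, as $n\to\infty$ through all integers,*
$$\sup_x\ \Pr\big(x\le\chi(G(n,1/2))\le x+n^{\lambda(n)-\varepsilon}\big)\longrightarrow0 .$$

In particular, intervals of length $n^{1/4-\varepsilon}$ always have probability $o(1)$. We do not treat the first half of the conjecture, and we do not try to determine the $n^{o(1)}$ factor.

Our starting point is an idea of Dubois and Mandler [6]. They sharpened the first-moment bound for 3-colourability by counting only rigid colourings, a notion from [2], and only inside a subspace of typical graphs. We make the same two restrictions. Here a graph is typical if its large independent sets are not too numerous, and a colouring is rigid if its large classes cannot be rearranged locally. These restrictions let us count clusters of nearly optimal colourings, and so show at a fixed $n$ that a few extra independent sets save a colour.

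Several other ingredients are borrowed. Planting independent sets is Heckel's device [9]. The analysis of class sizes follows [14, 10], and combining a weak second moment with a martingale is due to Frieze [7]. Clusters, overlap gaps and freezing are familiar from sparse problems [1, 8, 13]. The vertex exchange of Section 7 is modelled on that of Johansson, Kahn and Vu [12].

We first introduce the subspace and reduce the theorem to a statement about planting. We then compute expectations and solve the resulting optimization problem. Clusters, rigidity and exchanges follow, and the last section puts the counts together.

## 2 Typical graphs and planted sets.

Throughout, $G=G(n,1/2)$ has vertex set $V$, logarithms are natural, and
$$\gamma=2/\log2=2.885\ldots,\qquad K=\lceil(\log\log n)^2\rceil .$$
Let $t=a$ if $\theta\ge1/2$, and $t=a-1$ otherwise. Passing to a subsequence, we may assume that $\mu_t=n^{\tau+o(1)}$ for a constant $\tau\in[1/2,3/2]$. Then $\lambda(n)\to\tau/2-(\tau-1)_+$.

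Put $m_u=n^u2^{-\binom u2}/u!$, so that $m_u\sim\mu_u$ for $u\le t+2$. We have $t\sim\gamma\log n$, $2^{t/2}=\Theta(n/\log n)$ and $m_{u-1}/m_u=u2^{u-1}/n$. Hence $\Lambda=m_{t-1}/m_t=\Theta(n/\log n)$, and
$$m_{t-i}\le m_t\Lambda^i2^{-\binom i2}\qquad(i\ge-1),\tag{1}$$
with asymptotic equality for bounded $i$. The same ratio gives, for $u\in\{t-1,t\}$,
$$m_s\ge n^{(1/2-o(1))s}\quad(s\le t/2),\qquad m_s\ge m_u\,n^{(1/2-o(1))(u-s)}\quad(t/2\le s\le u).\tag{2}$$

Let $X_u$ count the independent $u$-sets. To *plant* a $u$-set is to choose a uniformly random $u$-set of vertices and delete all edges inside it. Successive choices are independent. We write $G^{(r)}$ for the result of planting $r$ sets of size $t$.

**Lemma 2.1.** *For $u\in\{t-1,t\}$, planting $r$ sets of size $u$ changes the law of $G$ by at most $r\,n^{o(1)}(\mu_u^{-1/2}+n^{-1})$ in total variation.*

*Proof.* Summing over intersection sizes and using (2),
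$$\frac{\operatorname{Var}X_u}{\mu_u^2}\le(1+o(1))\sum_{s=2}^u\binom us^2m_s^{-1}\le n^{o(1)}(\mu_u^{-1}+n^{-2}).\tag{3}$$
(For $s\le4$ use $m_s=n^{s-o(1)}$.) After one planting the law has density $X_u/\mu_u$, which settles $r=1$. Planting is a Markov kernel and so does not increase total variation. The triangle inequality gives the general case. ∎

**Lemma 2.2.** *With probability $1-O(n^{-1/3})$:*

* **(T1)** $X_{t+2}=0$, $X_{t+1}\le n^{0.9}$, $X_{t-1}\le2\mu_{t-1}$ *and* $X_{t-2}\le n^4$;
* **(T2)** *each set of $10K$ vertices lies in at most $(2t)^{4K}=n^{o(1)}$ independent sets of size greater than $t-K$.*

*Proof.* (T1) follows from Markov's inequality and (3).

Let $t-K<u,u'\le t+1$, so that $m_u,m_{u'}\le n^{K+2}$. The expected number of pairs of independent sets of these sizes sharing exactly $s$ vertices is at most $m_um_{u'}\binom us\binom{u'}s/m_s$. By (2) this is at most $n^{-2K}$ for $10K\le s\le t-10K$.

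A given vertex has $t-10K$ non-neighbours in a given $u$-set with probability at most $n^{-2+o(1)}$. So the expected number of independent $u$-sets with $2K$ such outside vertices is at most $n^{-K/2}$.

If neither configuration occurs, all the independent sets in (T2) lie inside one set of at most $t+1+2K$ vertices. The bound follows. ∎

These properties are increasing, that is, preserved by adding edges. For a graph $F$ on $V$, let $\Pr_F$ be the law of $G$ given that no edge of $F$ is present. This is a product measure, so Harris's inequality [3] gives
$$\Pr\nolimits_F(\mathcal B\cap\mathcal E)\le\Pr\nolimits_F(\mathcal B)\Pr\nolimits_F(\mathcal E)\qquad(\mathcal B\text{ decreasing},\ \mathcal E\text{ increasing}).\tag{4}$$
This allows us to take first moments inside increasing subspaces.

The rest of the paper proves the following statement.

**Proposition 2.3.** *Let $0<\varepsilon\le1/20$ and $R_*=\lceil n^{(\tau-1)_++2\varepsilon}\rceil$. Then whp $\chi(G^{(R_*)})<\chi(G)$.*

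*Proof of Theorem 1.1.* Plant $r=\lfloor n^{\tau/2-\varepsilon}\rfloor$ sets, in blocks of $R_*$. By Lemma 2.1, every intermediate graph is within $o(1)$ of $G$ in total variation. So each block lowers $\chi$ with probability $1-o(1)$, uniformly, and no block raises it. By Markov's inequality, whp at least half of the blocks lower it.

Thus whp $\chi(G^{(r)})<\chi(G)-\ell$, where $\ell=n^{\lambda(n)-4\varepsilon}$. Uniformly in $x$,
$$\Pr(\chi(G)\le x+\ell)\le\Pr(\chi(G^{(r)})<x)+o(1)=\Pr(\chi(G)<x)+o(1).$$
Since $\varepsilon$ can be arbitrarily small, the theorem follows. ∎

## 3 Counting colourings.

A *colouring* of a vertex set is an unordered partition of it into independent classes. The *profile* $\mathbf k=(k_u)$ of a partition records its number of classes of each size $u$. On a given set of $\nu=\sum uk_u$ vertices, the expected number of colourings with profile $\mathbf k$ is
$$E(\mathbf k)=\frac{\nu!}{n^{\nu}}\prod_u\frac{m_u^{k_u}}{k_u!}.\tag{5}$$

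Let $F(\sigma)$ be the graph of pairs lying in a common class of $\sigma$. A vertex of $V$ is *movable* for $\sigma$ if it has more than $t-K$ non-neighbours in a class not containing it. For a given vertex and a given class of size at most $t+1$, this has $\Pr_{F(\sigma)}$-probability at most $n^{-2+o(1)}$.

Let $F$ be a graph of maximum degree at most $\Delta=\log^{14}n$. A set $C$ is *touched* if $F[C]$ has an edge. It is *old* if $F[C]$ has a vertex of degree at least $t-K$.

**Lemma 3.1.** (a) *For any vertex set and any profile $\mathbf k$ on it with sizes at most $t+1$,*
$$\sum_\sigma\Pr\nolimits_F(\sigma\text{ is a colouring})\,n^{j(\sigma)/10}\le E(\mathbf k)\exp(n/\log^{10}n).$$
*The sum is over partitions with profile $\mathbf k$ and no old class, and $j(\sigma)$ is the number of touched classes.*

(b) *Fix $0<\rho<1$, and let $|U|\le\rho n$ and $u\le t+1$. Under $\Pr_F$, the expected number of independent $u$-sets that are not old and have at least $t/2$ vertices in $U$ is at most $3^u\rho^{t/2}m_u$.*

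*Proof.* Put $\xi=n2^{-K/4}$. Suppose $C$ is touched but not old, and $F[C]$ has $e$ edges and a spanning forest with $r$ edges. We claim that
$$n^{1/10}2^e\le\xi^r.\tag{6}$$
If $r\le t/2$, then $2^e\le2^{r(r+1)/2}\le n^{0.6r}$, which suffices. In all cases a component with $s$ vertices has at most $(s-1)(t-K)/2$ edges, so $2^e\le(n2^{-K/2})^r$. This suffices when $r>t/2$.

(a) Generate $\sigma$ by placing the $\nu$ vertices at random into $\nu$ slots grouped into classes. There are at most $\binom nr(t+1)^r$ rooted forests on the slots with $r$ edges, all inside classes. For a given forest, the roots can be filled in $\nu!/r!$ ways. If the forest is to map into $F$, the other slots can then be filled in at most $\Delta^r$ ways. By (6), the sum divided by $E(\mathbf k)$ is at most
$$\sum_r\frac{(n(t+1)\Delta\xi)^r}{r!^2}\le\exp\big(2\sqrt{n(t+1)\Delta\xi}\big).$$
This is small enough, since $2^{K/8}$ exceeds every power of $\log n$.

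(b) Give weight $1/\rho$ to vertices of $U$ and weight 1 to the others, so the total weight is at most $2n$. In an ordered $u$-tuple, each position is either a root of the forest or an $F$-neighbour of another position. So the sum of $\xi^r\rho^{-|C\cap U|}$ over tuples is at most $(2n+u\Delta\xi/\rho)^u\le(3n)^u$. Now multiply by $\rho^{t/2}2^{-\binom u2}/u!$. ∎

## 4 The optimal profile.

We write $p_i$ for the proportion of classes of size $t-i$. Put $\bar\imath=\gamma+1-\tau\in(2.38,\,3.39)$ and
$$h(x)=x+(1-x)\log(1-x),\qquad H(p)=\sum_ip_i\log\frac{2^{-\binom i2}}{p_i},$$
$$\psi(q)=\frac1\gamma\sum_iq_i(i+\tau-1)-h\Big(\sum_iq_i\Big).$$
Let $x^*$ be the largest $x\in[0,1]$ with $h(x)\le(\tau-1)x/\gamma$. It is positive exactly when $\tau>1$.

Let $A(z)$ be the mean of the distribution on $i\ge0$ with weights $z^i2^{-\binom i2}$. The function $A$ is increasing. Direct summation gives $A(3/2)<1.31$ and $A(2)<1.7$. Also $A(8)>3.5$, because the weights for $z=8$ extend symmetrically about $3.5$.

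For a large integer $I$, consider the distribution on $\{0,\dots,I\}$ with
$$p_0=\min\Big\{(1-1/I)x^*,\ \Big(\sum_{i=0}^Iz^i2^{-\binom i2}\Big)^{-1}\Big\},\qquad p_i\propto z^i2^{-\binom i2}\quad(1\le i\le I).$$
Its mean is at most $1+A(3/2)$ when $z=3$, and exceeds $3.4$ when $z=8$. Choose $z\in(3,8)$ so that the mean is $\bar\imath$, and call the result $p^I$.

Along a subsequence of $I$, the distributions $p^I$ tend to a limit $p^*$ with mean $\bar\imath$, and $H(p^I)\to H^*:=H(p^*)$. For some $c_0>0$ and $z\in[3,8]$,
$$p^*_i=c_0z^i2^{-\binom i2}\quad(i\ge1),\qquad p_0^*\le\min(c_0,x^*),\qquad p_0^*\in\{c_0,x^*\}.$$
Moreover $p_0^*<1/11$, and $p_0^*>0$ exactly when $\tau>1$.

**Lemma 4.1.** *If $0\le q\le p^I$ and $q\ne0,p^I$, then $\psi(q)>0$. If $0\le q\le p^*$, then $\psi(q)>0$ except when $q=0$, when $q=p^*$, and possibly when $q=(p_0^*,0,0,\dots)$.*

*Proof.* Let $p$ be either distribution, and put $P_i=p_0+\dots+p_i$. For a given total mass $x$, the function $\psi$ is minimized uniquely by filling the lowest indices first. Call the minimum $\psi_0(x)$. It is strictly concave between consecutive $P_i$ and vanishes at 0 and 1. On $(0,P_0]$ it is positive, except at $x^*$.

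It remains to show that $\psi_0(P_i)>0$ when $i\ge1$ and $w=1-P_i>0$. Take the first $i$ for which this fails. The left derivative at $P_i$ is then negative, that is, $(i+\tau-1)/\gamma+\log w<0$. Let $e_i$ be the conditional mean of $l-i$ under $p$, given $l>i$. Then $e_i\le1+A(z2^{-i-1})\le1+A(2)<\gamma$. Hence
$$\psi_0(P_i)=w\Big(1-\log w-\frac{i+\tau-1+e_i}\gamma\Big)>w\Big(1-\frac{e_i}\gamma\Big)>0,$$
a contradiction. ∎

Define
$$g(k)=k\big(H^*+\log(em_t/k)\big)+(tk-n)\log\Lambda-n .$$
In the range $t-n/k=O(1)$ we have $g(k)/k=(t-n/k-\bar\imath+o(1))\log n$ and $g'(k)\sim\gamma\log^2n$. So $g$ has a unique zero $k_0$ in this range, and $t-n/k_0\to\bar\imath$.

From now on, $D$ denotes a set of at most $\log^3n$ vertices. Consider a profile $\mathbf k$ on $V\setminus D$ with $k$ classes, sizes at most $t+1$ and proportions $p$. By (1), (5) and Stirling's formula,
$$\log E(\mathbf k)\le g(k)+k(H(p)-H^*)+O(\log^4n).\tag{7}$$
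Equality holds up to $o(k)$ if $p$ has bounded support.

Suppose also that the mean of $p$ tends to $\bar\imath$, so that $k\log n\sim n/\gamma$. Let $\mathbf l\le\mathbf k$, $q_i=l_{t-i}/k$ and $w=1-\sum q_i$. The same formulas give
$$\log E(\mathbf k-\mathbf l)\le n\Big(w\log w-w+\frac1\gamma\sum_i(p_i-q_i)(i+\tau-1)\Big)+o(n)=-n\psi(q)+o(n).\tag{8}$$

**Lemma 4.2.** *There is an integer $k_1=k_0+o(n/\log^3n)$ such that $\Pr(\chi(G)>k_1)\le1/n$.*

*Proof.* Fix $\eta>0$ and let $k=\lceil k_0+\eta n/\log^3n\rceil$. Choose a profile $\mathbf k$ on $V$ with $k$ classes, whose proportions tend to $p^I$ and have the same support. This is possible by adjusting $k_{t-1}$ and $k_{t-2}$. If $I$ is a large enough constant, (7) gives $E(\mathbf k)\ge1$.

Let $Y$ count the colourings with this profile that have no movable vertex. By Harris's inequality, $\mathbf EY\ge E(\mathbf k)\exp(-n^{o(1)})$. Two classes from two such colourings are equal or share at most $t-K$ vertices, since otherwise a vertex of their symmetric difference would be movable. Summing over the profile $\mathbf l$ of the common classes, Lemma 3.1(a) gives
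$$\frac{\mathbf EY^2}{(\mathbf EY)^2}\le\exp\Big(\frac{2n}{\log^{10}n}\Big)\sum_{\mathbf l\le\mathbf k}\frac{E(\mathbf k-\mathbf l)}{E(\mathbf k)}\prod_u\binom{k_u}{l_u}.$$
The sum has polynomially many terms. Let $xn=\sum ul_u$, and let $\delta>0$ be a small constant.

* If $x\le\delta$, then by (5) the term is at most $\prod_u\big(k^2(1-\delta)^{-u}/m_u\big)^{l_u}/l_u!$. Every size in use has $m_u\ge n^{1+c}$ for a constant $c>0$, because size $t$ is used only when $\tau>1$. So these terms sum to at most $\exp(n^{1-c/2})$.
* If $\delta\le x\le1-\delta$, the term is at most 1, by (8) and Lemma 4.1.
* If $x\ge1-\delta$, the term is at most $\prod_u(km_u\delta^u)^{k_u-l_u}\le1$.

Hence $\Pr(\chi\le k)\ge\exp(-3n/\log^{10}n)$. The Shamir–Spencer inequality $\Pr(|\chi-\mathbf E\chi|\ge s)\le2e^{-s^2/2n}$ now gives $\Pr(\chi>k+n/\log^4n)\le1/n$. Finally let $\eta$ tend to 0 slowly. ∎

**Lemma 4.3.** *There is a sequence $\eta_n\to0$ such that, with probability $1-O(n^{-1/3})$, every colouring of every $G-D$ with at most $k_1$ classes has sizes at most $t+1$ and satisfies*
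$$\sum_i(|i|+1)\,|p_i-p_i^*|\le\eta_n.$$

*Proof.* Assume (T1), so that $p_{-1}\to0$. The expected number of families of disjoint independent $t$-sets covering $xn$ vertices is $\exp\big(n((\tau-1)x/\gamma-h(x)+o(1))\big)$. So we may assume $p_0\le x^*+o(1)$. There are $e^{O(\log^4n)}$ pairs $(D,\mathbf k)$, so we may also assume that every profile which occurs has $\log E(\mathbf k)\ge-\log^5n$.

Since $H$ is bounded above, (7) gives $g(k)\ge-O(k)$. Therefore $k=k_0+O(n/\log^3n)$, and the mean of $p$ tends to $\bar\imath$. Since $g(k)\le g(k_1)=o(k)$, (7) also gives $H(p)\ge H^*-o(1)$.

Let $\mathrm{KL}$ be the relative entropy of $p$ with respect to $p^*$, after conditioning both on $i\ge1$. Substituting the form of $p^*$ gives
$$H^*-H(p)=\varphi(p_0)-\varphi(p_0^*)+(1-p_0)\,\mathrm{KL}+o(1),$$
where
$$\varphi(x)=x\log\frac x{c_0}+(1-x)\log\frac{1-x}{1-p_0^*}.$$
The function $\varphi$ is strictly convex, and on $[0,x^*]$ it is minimized at $p_0^*$. Hence $p\to p^*$. The means converge too, so Scheffé's lemma gives the weighted convergence. ∎

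A partition of some $V\setminus D$ is *admissible* if it has at most $k_1$ classes and satisfies the conclusion of Lemma 4.3. A graph is *typical* if it satisfies (T1) and (T2) and all its colourings of sets $V\setminus D$ with at most $k_1$ classes are admissible. This is an increasing property. By (8) with $\mathbf l=0$, the expected number of admissible colourings is at most $e^{o(n)}$.

## 5 Clusters.

Say that $F$ *$\eta$-decides* a partition with $k$ classes if one of the following holds:

1. all but at most $\eta k$ of its classes are old;
2. at most $\eta k$ of its classes of size other than $t$ are touched.

**Lemma 5.1.** *For each $\eta>0$ there is $c>0$ with the following property. Let $F$ have maximum degree at most $\Delta$, and let $\mathcal E$ be an increasing event consisting of typical graphs. Then*
$$\Pr\nolimits_F\big(\mathcal E,\text{ and some admissible colouring is not $\eta$-decided by }F\big)\le e^{-cn}\Pr\nolimits_F(\mathcal E).$$

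*Proof.* An old set contains a vertex together with $10K-1$ of its $F$-neighbours. By (T2), a typical graph therefore has at most $n^{1+o(1)}$ old independent sets. So it has at most $e^{o(n)}$ families of at most $k_1$ such sets.

Split a colouring into its old classes $\sigma_1$ and the rest $\sigma_2$. The previous paragraph gives
$$\sum_{\sigma_1}\Pr\nolimits_F(\mathcal E,\ \sigma_1\text{ is a colouring})\le e^{o(n)}\Pr\nolimits_F(\mathcal E).$$
Given this event, (4) bounds the probability that $\sigma_2$ is a colouring by its $\Pr_F$-probability.

Fix $D$ and the profiles. Let $q$ be the profile of $\sigma_1$ divided by $k$, and let $j$ be the number of touched classes of $\sigma_2$. By Lemma 3.1(a) and (8), the sum over $\sigma_2$ is at most
$$\exp\big(-n\psi(q)-\tfrac1{10}j\log n+o(n)\big).$$
By Lemma 4.1 and admissibility, $\psi(q)\ge-o(1)$.

If the colouring is not $\eta$-decided, there are two possibilities. Either $j\ge\eta k/2$, or $q$ has total mass at most $1-\eta$ and mass at least $\eta/2$ outside $i=0$. In the second case $\psi(q)$ is bounded away from 0, by Lemma 4.1 and compactness. In both cases the bound is exponentially small. There are only $e^{o(n)}$ choices of $D$ and the profiles. ∎

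Two partitions $\sigma,\sigma'$ are *near* if $F(\sigma)$ and $F(\sigma')$ share at least $tn/4$ pairs, and *far* otherwise. Let $N_k(D)$ be the largest size of a family of pairwise far colourings of $G-D$, each with at most $k$ classes. Put $N^*=\exp(\log^4n)$.

For each $D$, fix an order on the admissible partitions of $V\setminus D$ in which those with fewer classes come first. An admissible colouring $\sigma$ of $G-D$ is a *leader* if no earlier colouring is near it. It has *rank at most $M$* if there is no family of $M$ pairwise far colourings all earlier than $\sigma$.

Leaders are pairwise far, so in any graph at most $M$ leaders have rank at most $M$. Given that $\sigma$ is a colouring, being a leader of rank at most $M$ is an increasing event.

**Lemma 5.2.** *With probability $1-O(n^{-1/3})$, the graph $G$ is typical, $\chi(G)\le k_1$, and every admissible colouring is $o(1)$-decided by each of the following graphs:*

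* *$F(\sigma)$, for any admissible colouring $\sigma$;*
* *$F(\sigma_1)\cup\dots\cup F(\sigma_m)$, for any $m\le\log^{12}n$ leaders of rank at most $N^*$ of the same $G-D$.*

*Proof.* Apply Lemma 5.1 to each possible $\sigma$, taking $\mathcal E$ to be typicality. Apply it also to each possible tuple, including in $\mathcal E$ the increasing conditions that define leaders and ranks. In both cases the expected number of objects is $e^{o(n)}$. Sum the bounds and let $\eta$ tend to 0 slowly. ∎

Call such a graph *good*. In a good graph, two admissible colourings share either $(1/2-o(1))tn$ pairs or at most $0.06\,tn$ pairs. Each has $(1/2+o(1))tn$ pairs in all. Nearness is therefore an equivalence relation on admissible colourings, and adding or removing one class does not affect it.

For fixed $D$, call the equivalence classes *clusters*. Each cluster has exactly one leader. For $k\le k_1$, the leaders with at most $k$ classes are the first $N_k(D)$ leaders.

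## 6 Rigid colourings.

Fix a constant $J\ge30$, put $\rho=e^{-J}$, and take $J$ large enough that $\sum_{i>J}p_i^*<\rho/3$. We may take $J$ as large as we like.

Call a set *large* if its size is between $t-J$ and $t+1$. Let $W(\sigma)$ be the set of vertices of $V$ in no large class of $\sigma$. It contains $D$, and it has at most $\rho n/2$ elements when $\sigma$ is admissible. Two sets are *copies* of each other if they share more than $t-K$ vertices.

An admissible colouring $\sigma$ of $G-D$ is *rigid* if:

* **(R1)** no vertex of $D$ is movable, and no class contains more than $K$ movable vertices;
* **(R2)** whenever $U$ is the union of $W(\sigma)$ and $\ell\ge0$ classes, with $|U|\le\rho n$, there are at most $\ell/2$ disjoint large independent sets that have no copy in $\sigma$ and have at least $t/2$ vertices in $U$.

**Lemma 6.1.** *Fix $D$ and $0<\phi\le1$. With probability at least $1-n^{-1+o(1)}/\phi$, for every $M\le N^*$, at most $\phi M$ leaders of $G-D$ of rank at most $M$ are not rigid.*

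*Proof.* Work first under $\Pr_{F(\sigma)}$. A given vertex is movable with probability at most $n^{-1+o(1)}$, and these events are independent for vertices in the same class. So (R1) fails with probability at most $n^{-1+o(1)}$.

For a given $U$, Lemma 3.1(b) bounds the expected number of sets in (R2) by $(J+2)3^{t+1}\rho^{t/2}n^{J+2}\le n^{-6}$. Disjoint sets involve disjoint pairs. So (R2) fails with probability at most $\sum_\ell n^\ell n^{-6(\lfloor\ell/2\rfloor+1)}=O(n^{-5})$.

Failure of rigidity is a decreasing event. By (4), the expected number of non-rigid leaders of rank at most $M$ is at most $Mn^{-1+o(1)}$. Now apply Markov's inequality to the $O(\log^4n)$ relevant powers of two. ∎

**Lemma 6.2.** *In a good graph, let $\sigma$ and $\sigma'$ be near rigid colourings of $G-D$ and $G-D'$. Then $D'\subseteq W(\sigma)$.*

*Proof.* Let $\mathcal A$ be the family of large classes of $\sigma$ with no copy in $\sigma'$, and define $\mathcal A'$ symmetrically. By Lemma 5.2 both have $o(k_1)$ members. So $U=W(\sigma)\cup\bigcup\mathcal A$ has at most $\rho n$ vertices.

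Let $B\in\mathcal A'$ and $v\in B\setminus U$. The class $C$ of $v$ in $\sigma$ has a copy $C'\in\sigma'$, and $C'\ne B$. The vertex $v$ has no neighbour in $C\cap C'$, so it is movable for $\sigma'$. By (R1), $B$ has at most $K$ vertices outside $U$. Then (R2) gives $|\mathcal A'|\le|\mathcal A|/2$. By symmetry, both families are empty.

So a vertex of $D'\setminus W(\sigma)$ would lie in a class of $\sigma$ with a copy in $\sigma'$. It would then be movable for $\sigma'$, contrary to (R1). ∎

This gives two ways to produce many clusters. The first is to leave random vertices uncoloured.

**Lemma 6.3.** *Fix $0<\zeta<1/4$ and let $L=\lceil\log^2n\rceil$. Let $v_1,\dots,v_L$ be distinct uniformly random vertices, and put $D_j=\{v_1,\dots,v_j\}$. Then whp $N_{\chi(G)}(D_L)\ge n^{(1-3\zeta)L}$.*

*Proof.* Take $\rho\le\zeta/4$ and $k=\chi(G)$. Whp $G$ is good and the conclusion of Lemma 6.1 holds for every $D_j$ with $\phi=n^{\zeta-1}$. The numbers $M_j=\min(N^*,N_k(D_j))$ are non-decreasing, and $M_0\ge1$.

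Call step $j$ *successful* if $v_{j+1}\notin W(\sigma)$ for at least half of the first $M_j$ leaders $\sigma$ of $G-D_j$. Given a good $G$ and the earlier vertices, this has probability at least $1-2\rho$. So whp at least $(1-\zeta)L$ steps are successful.

At a successful step, at least $M_j/4$ of these leaders are rigid and have $v_{j+1}\notin W(\sigma)$. Deleting $v_{j+1}$ sends them to distinct clusters of $G-D_{j+1}$, whose leaders have at most $k$ classes. By Lemma 6.2, none of the latter leaders is rigid. Hence $M_{j+1}\ge\min(N^*,n^{1-\zeta}M_j/4)$, and the bound follows. ∎

The second is to use the freedom of choosing among several planted sets.

**Lemma 6.4.** *Fix $D$ with $|D|\le\log^3n-t$, and plant $t$-sets $T_1,\dots,T_R$, where $R\le n^{0.6}$. With probability $1-O(n^{-1/3})$, for all $k\le k_1$ and all integers $M\le N^*$, the value of $N_k(D)$ in $G^{(R)}$ is at least*
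$$\frac12\sum_{j=1}^R\min\big(M,\,N_{k-1}(D\cup T_j)\big),$$
*where the summands are evaluated in $G$.*

*Proof.* Let $M_j$ be the $j$-th summand, and take the first $M_j$ leaders of $G-D-T_j$. Discard those that are not rigid. Discard also those $\sigma$ for which $T_i\subseteq W(\sigma)$ for some $i\ne j$.

By Lemma 6.1 and a union bound over $j$, the first rule removes at most a quarter of each list, with the required probability. A given leader falls under the second rule with probability at most $R\rho^t\le n^{-10}$, since the other sets are independent of it. Markov's inequality at powers of two shows that this rule also removes at most a quarter of each list, simultaneously for all list lengths.

By Lemma 6.2, the remaining colourings are pairwise far, even when they come from different lists. Add $T_j\setminus D$ as a class to those from list $j$. The results are pairwise far colourings of $G^{(R)}-D$. ∎

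## 7 Exchanging vertices.

We next show that when there are many clusters, the uncoloured set can be moved at little cost.

**Lemma 7.1.** *With probability $1-O(1/n)$, the following holds for all $D$, $v\in D$, $y\notin D$, $k$ and $M\le N^*$. Suppose $G-D$ has $M$ pairwise far colourings, each with at most $k$ classes of size at most $t+1$. Suppose that every vertex other than $y$ shares a class with $y$ in at most $M/\log^9n$ of them. Then*
$$N_k(D-v+y)\ge(1-1/\log n)M.$$

*Proof.* Fix the parameters and condition on $G'=G-D-y$. The neighbourhoods of $y$ and $v$ in $G'$ are independent uniform points of $\{0,1\}^{V(G')}$. Let $\mathcal A$ be the set of neighbourhoods of $y$ for which the hypothesis holds. Let $\mathcal B$ be the set of neighbourhoods of $v$ for which the conclusion fails.

Take $\omega\in\mathcal A$ and a family that witnesses this. Let $b_x$ be the proportion of its members in which $x$ shares a class with $y$. Then $\sum b_x^2\le t/\log^9n$.

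Take $\omega'\in\mathcal B$ and replace $y$ by $v$ in each member. The partitions stay pairwise far, so more than a proportion $1/\log n$ of them must fail to be colourings. Hence
$$\sum_{x:\ \omega_x\ne\omega'_x}b_x\ge1/\log n .$$
Thus every point of $\mathcal A$ has convex distance $d=\Omega(\log^3n)$ from $\mathcal B$. Talagrand's inequality [17] gives $\Pr(\mathcal A)\Pr(\mathcal B)\le e^{-d^2/4}$. There are only $e^{O(\log^4n)}$ choices of the parameters. ∎

From now on, *good* includes this property.

**Lemma 7.2.** *There is $\beta=1-p_0^*-o(1)$ with the following property. Let $G$ be good, $k\le k_1$, $u\in\{t-1,t\}$, $|D|\le\log^3n-t$ and $v\in D$. Let $M$ be an integer with $n^8\le M\le\min(N^*,N_k(D))$. Then there is an integer $M'\le M$ such that, for a uniformly random $u$-set $T$,*
$$\mathbf E_T\min\big(M',\,N_{k-1}((D-v)\cup T)\big)\ge\tfrac12\beta^uM'.$$
*Moreover $M'\ge Mn^{-4}$, and $M'\ge Mn^{-\tau-o(1)}$ if $u=t$.*

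*Proof.* We first exchange one vertex. Let $D_1$ be any set of at most $\log^3n$ vertices and let $v_1\in D_1$. Let $\mathcal F$ consist of the first $Q$ leaders of $G-D_1$, where $n\le Q\le\min(N^*,N_{k-1}(D_1))$.

Call a pair *heavy* if it lies in a common class in at least $Q/\log^{10}n$ members of $\mathcal F$. Random sampling shows that there are members $\sigma_1,\dots,\sigma_m$, with $m\le\lceil3\log^{11}n\rceil$, such that $\bigcup F(\sigma_i)$ contains every heavy pair.

Let $\sigma$ be any other member. Let $b_j$ be the number of its classes of size other than $t$ that are touched by $F(\sigma_1)\cup\dots\cup F(\sigma_j)$. Since $\sigma$ is far from each $\sigma_j$, we have $b_j-b_{j-1}=o(k_1)$. By Lemma 5.2, each $b_j$ is either $o(k_1)$ or at least $k_1/2$. These estimates are uniform and $b_0=0$, so $b_m=o(k_1)$. Hence at most $(p_0^*+o(1))n$ vertices lie in classes of $\sigma$ that contain a heavy pair.

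Let $\mathcal F_y$ consist of the members in which the class of $y$ contains no heavy pair. The average of $|\mathcal F_y|$ over $y$ is at least $(1-p_0^*-o(1))Q$. If $|\mathcal F_y|\ge Q/\log n$, Lemma 7.1 applies to $\mathcal F_y$.

Now put $f=\min(M',N_{k-1})$, for any integer $M'\le N^*$. Taking $Q=f(D_1)$ when this is at least $n$, we obtain
$$\mathbf E_y\,f(D_1-v_1+y)\ge\beta f(D_1)-n.\tag{9}$$
Here $y$ may be uniform on any subset of $V\setminus D_1$ that omits $O(\log^3n)$ vertices.

Each of the first $M$ leaders of $G-D$ has $\Omega(n/t)$ classes of size $u-1$. So some set $S$ of that size is a class of $M'=\Omega(Mn/(tX_{u-1}))$ of them. By (T1), $M'$ satisfies the stated bounds. Also $N_{k-1}(D\cup S)\ge M'$.

Apply (9) $u$ times, exchanging the vertices of $S+v$ for distinct random vertices outside $D\cup S$. The resulting expectation is at least $\beta^uM'-un$. A uniform $u$-set avoids $D\cup S$ with probability $1-o(1)$, which completes the proof. ∎

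## 8 The final count.

Fix $0<\varepsilon\le1/20$ and put $N_0=n^{10t}$. We plant sets in a polylogarithmic number of rounds. By Lemma 2.1, the graph at the start of each round will be within $n^{-c}$ of $G$ in total variation, for some $c>0$. So whp all these graphs are good, and the conclusion of Lemma 6.4 holds in every round where it is used.

**Lemma 8.1.** *If $\tau\le1$, let $u=t$ and $R=\lceil n^\varepsilon\rceil$. If $\tau>1$, let $u=t-1$ and $R=\lceil n^{0.35}\rceil$. Plant $tR$ sets of size $u$. Whp, for every $k\le k_1$ such that $N_k(\emptyset)\ge N_0$ in $G$, the new graph has chromatic number less than $k$.*

*Proof.* We have $\beta^u=n^{-o(1)}$ when $\tau\le1$, and $\beta^u\ge n^{-0.31}$ always. So $R\beta^u\ge n^c$ for some $c>0$.

By (T1) and the pigeonhole principle, some set $D$ of size $t-1$ has $N_{k-1}(D)\ge N_0n^{-4}$.

Suppose that at the start of a round $N_{k-1}(D)\ge M$, and choose $v\in D$. By Lemma 7.2, a random $u$-set $T$ satisfies $N_{k-2}((D-v)\cup T)\ge Mn^{-5}$ with probability at least $\beta^u/4$. One of the next $R$ planted sets does so, except with probability $e^{-n^c/4}$. Using it as a class gives $N_{k-1}(D-v)\ge Mn^{-5}$ in the new graph.

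After $t-1$ rounds, $D$ is empty and the count is still positive. The failure probabilities can be summed over $k$. ∎

**Proof of Proposition 2.3 when $\tau\le1$.** Let $k=\chi(G)$ and $R=\lceil n^\varepsilon\rceil$. Lemma 6.3 with $\zeta=\varepsilon/12$ gives, whp,
$$N_k(D_L)\ge n^{(1-\varepsilon/4)L}.$$

We put the vertices $v_L,\dots,v_1$ back one at a time, planting $R$ sets of size $t$ for each. Suppose that the current graph has $N_k(D_j)\ge M$, with $N_0\le M\le N^*$. Apply Lemma 7.2 with $u=t$ and $v=v_j$. By Chernoff's bound, except with probability $\exp(-n^{\varepsilon/2})$, the new sets satisfy
$$\sum_{i=1}^R\min\big(M',N_{k-1}(D_{j-1}\cup T_i)\big)\ge\tfrac14R\beta^tM'\ge Mn^{\varepsilon-\tau-o(1)}.$$
The set $D_{j-1}$ is independent of the current graph, so Lemma 6.4 applies. Since $\tau\le1$, the next graph has $N_k(D_{j-1})\ge Mn^{-1+\varepsilon/2}$.

Putting a vertex back thus costs less than was gained, on average, by removing one. After $L$ rounds,
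$$N_k(\emptyset)\ge n^{\varepsilon L/4}\ge N_0,$$
and the count has stayed above $N_0$ throughout. By Lemma 8.1, a further $tR$ planted sets bring the chromatic number below $k$. We have used $(L+t)R\le R_*$ sets in all. ∎

**Proof of Proposition 2.3 when $\tau>1$.** We show that optimal colourings form few clusters, but that planting $t$-sets multiplies their number for as long as $\chi$ does not fall.

*Step 1: whp $N_{\chi(G)}(\emptyset)<N_0$.* The vertex exposure martingale gives $\operatorname{Var}\chi\le n$. By (3) and the Cauchy–Schwarz inequality, planting one $(t-1)$-set lowers $\mathbf E\chi$ by
$$-\operatorname{Cov}(\chi,X_{t-1})/\mu_{t-1}\le n^{-1/2+o(1)}.$$
A single planting lowers $\chi$ by at most $t$. By Lemma 2.1, $r=t\lceil n^{0.35}\rceil$ plantings therefore lower $\mathbf E\chi$ by at most
$$r\big(n^{-1/2+o(1)}+tr\,n^{-1+o(1)}\big)=o(1).$$
So whp they leave $\chi$ unchanged. Lemma 8.1 now gives the claim.

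*Step 2: a random $t$-set is often useful.* Fix a power of two $M\le N_0$. For a $t$-set $T$ put
$$f_k(T)=\min(M,N_{k-1}(T)),\qquad \Sigma_k(G)=\sum_Tf_k(T),\qquad Z=\sum_{T\text{ independent}}\frac{f_{\chi(G)}(T)}{\Sigma_{\chi(G)}(G)},$$
with $0/0=0$. Let $G^T$ be $G$ with the edges inside $T$ deleted. Then $f_k(T)$ is the same in $G$ and $G^T$. Also $\Sigma_k(G^T)\ge\Sigma_k(G)$ and $\chi(G)-t\le\chi(G^T)\le\chi(G)$. Conditioning on $T$ being independent, we obtain
$$\mathbf EZ\le2^{-\binom t2}\,\mathbf E\sum_{k=\chi(G)-t}^{\chi(G)}\ \sum_T\frac{f_k(T)}{\Sigma_k(G)}\le(t+1)2^{-\binom t2}.$$
So with probability $1-n^{-\varepsilon/3+o(1)}$ we have $Z\le n^{\varepsilon/3}2^{-\binom t2}$, simultaneously for all these $M$.

Suppose also that $G$ is good, $k=\chi(G)$ and $N_k(\emptyset)\ge M$. Since $p_0^*>0$, each of the first $M$ leaders has $\Omega(n/t)$ classes of size $t$. The numerators in $Z$ therefore sum to $\Omega(Mn/t)$. It follows that
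$$\mathbf E_Tf_k(T)=\Sigma_k(G)\Big/\binom nt\ge Mn^{1-\tau-\varepsilon/2}.$$

*Step 3: doubling.* Plant $R=\lceil n^{\tau-1+\varepsilon}\rceil$ sets of size $t$. By Step 2, Chernoff's bound and Lemma 6.4, the new graph has $N_k(\emptyset)\ge2M$, except with probability $n^{-c}$.

Start with $k=\chi(G)$ and $M=1$, and repeat this for $\lceil\log_2N_0\rceil=O(\log^2n)$ rounds. Whp, either the chromatic number falls below $k$, or the final graph has chromatic number $k$ and $N_k(\emptyset)\ge N_0$. By Step 1 and Lemma 2.1, the second alternative has probability $o(1)$. We have used at most $R_*$ sets. ∎

This proves Proposition 2.3, and with it Theorem 1.1.
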